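\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
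\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\PrL}{\mathbf{Pr}}
\newcommand{\uuMext}{\mathbf{Mext}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\Ptop}{\mathsf{P}^{\mathrm{top}}}
\newcommand{\bt}{\boxtimes}
\newcommand{\ot}{\otimes}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\sVect}{\mathrm{sVect}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sq}{\mathrm{Sq}}
\DeclareMathOperator{\Mext}{Mext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\sign}{sign}

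\begin{document}

\title[Minimal extensions and spin bordism]{Minimal non-degenerate extensions of symmetric fusion categories and spin bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the group of minimal non-degenerate extensions of an arbitrary symmetric fusion category $\Rep(G,t)$. It is dual to the bordism group of oriented $4$-manifolds with a spin-$G$ structure on the boundary. We decompose this group into cyclic factors for every pointed super-Tannakian category, and show that every subgroup of $\ZZ_{16}$ occurs as the group of central charges for some $(G,t)$. The same method identifies the group of obstructions to the existence of minimal extensions.
\end{abstract}

\maketitle

\section{Introduction}

The symmetric center $\E$ of a braided fusion category $\B$ measures the degeneracy of its braiding. A non-degenerate braided fusion category $\M$ containing $\B$ satisfies $\FPdim(\M)\geq\FPdim(\B)\FPdim(\E)$, and it is called a \emph{minimal extension} of $\B$ when equality holds. The case $\B=\E$ is basic. Lan, Kong, and Wen \cite{LKW} showed that the minimal extensions of $\E$ form an abelian group $\Mext(\E)$. They proposed this group as the classification of invertible $2+1$-dimensional phases with symmetry $\E$, modulo the $E_8$ phase.

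By Deligne's theorem, $\E=\Rep(G,t)$ for a finite group $G$ and a central element $t$ with $t^2=1$. One has $\Mext(\Rep(G))\cong H^3(G,\kk^\times)$ and $\Mext(\sVect)\cong\ZZ_{16}$ \cite{Kit,LKW}. Nikshych \cite{N} proved a K\"unneth formula for $\Mext$, found the factors of a four-step filtration of $\Mext(\Rep(G,t))$ for abelian $G$, and determined the group itself for $G=\ZZ_{2^n}$ and $G=\ZZ_2\times\ZZ_2$. Parameterizations by cohomological data appear in \cite{ABK,BCHM,GVR}. Johnson-Freyd and Reutter \cite[Section 4]{JR} outlined an obstruction theory in twisted supercohomology, conditional on a higher Morita theory. Its Tannakian case was proved in \cite{JOY}.

A different classification of invertible phases uses spin bordism \cite{KTTW,FH}, and the two are expected to agree. When $\langle t\rangle$ is a direct factor of $G$, the comparison reduces by \cite{N} to the cochain description of three-dimensional spin bordism in \cite{BM}; see also \cite{KT}. In this paper we prove the agreement for all $(G,t)$ and use it for computations.

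A \emph{spin-$G$ structure} on an oriented $n$-manifold is a lift of its structure group to $(\Spin(n)\times G)/\langle(-1,t)\rangle$. Let $\Omega_n^{G,t}$ be the bordism group of closed spin-$G$ manifolds of dimension $n$. Let $\Omega(G,t)$ be the relative bordism group of compact oriented $4$-manifolds with a spin-$G$ structure on the boundary. Our results are as follows.

In Section~\ref{sect descent} we prove a descent theorem for minimal extensions. In Section~\ref{sect bordism} we deduce from it the main result, Theorem~\ref{main}: for every $(G,t)$ there is a group isomorphism
\begin{equation}\label{main iso}
\Mext(\Rep(G,t))\cong\Hom(\Omega(G,t),\,\kk^\times).
\end{equation}
We also treat the existence of minimal extensions. For categories with symmetric center $\E$, the obstruction lies in the cokernel of the homomorphism of Witt groups $W\to W(\E)$. Theorem~\ref{Witt} extends the result of \cite{JOY} to super-Tannakian $\E$ and gives
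\begin{equation}\label{coker iso}
\Coker\big(W\to W(\Rep(G,t))\big)\cong\Hom(\Tors\Omega_4^{G,t},\,\kk^\times).
\end{equation}

In Section~\ref{sect pointed} we decompose $\Mext(\Rep(A,t))$ into cyclic groups for every finite abelian group $A$ (Theorem~\ref{pointed}). This determines the group whose filtration factors were computed in \cite{N}. The answer agrees with the classification of phases of central charge zero that Wang, Lin, and Gu \cite{WLG} obtained under physical assumptions.

In Section~\ref{sect examples} we consider non-abelian examples. By \eqref{main iso}, the number of central charges of minimal extensions of $\Rep(G,t)$ is the least positive signature of a closed spin-$G$ $4$-manifold. We show that it takes each of the values $1,2,4,8,16$. In particular, there is a super-Tannakian category all of whose minimal extensions are Drinfeld centers.

The idea of descending from $\sVect$, and the resulting role of twisted supercohomology, are taken from \cite{JR} and from the classification of fusion $2$-categories \cite{DHJ}. Our proofs do not use the conditional statements of \cite{JR}.

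\section{Preliminaries}

The ground field $\kk$ is algebraically closed of characteristic $0$. Higher categories are written in boldface and spectra in sans serif. Higher groupoids are identified with spaces, and their limits and colimits are homotopy limits and colimits. Manifolds are smooth. For $t=1$ the isomorphisms \eqref{main iso} and \eqref{coker iso} are results of \cite{LKW} and \cite{JOY}, because $\Omega(G,1)=H_3(G,\ZZ)$ and $\Omega_4^{G,1}=\ZZ\oplus H_4(G,\ZZ)$. So from now on $t\neq1$, and we put $\Gamma=G/\langle t\rangle$.

\subsection{Minimal extensions and Witt groups}\label{prelim Witt}

We use the theory of braided fusion categories and \'etale algebras from \cite{DGNO,DMNO,DNO}. For an \'etale algebra $\Lambda$ in $\M$, we write $\M_\Lambda$ for the category of $\Lambda$-modules and $\M_\Lambda^0$ for that of local modules.

A braided fusion category $\B$ is \emph{non-degenerate over} $\E$ if its symmetric center is identified with $\E$. Its minimal extensions form a $2$-groupoid $\uuMext(\B)$. If $\Lambda\in\E$ is a connected \'etale algebra, then $\B_\Lambda$ is non-degenerate over $\E_\Lambda$, and there is a map
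\begin{equation}\label{condense}
\uuMext(\B)\to\uuMext(\B_\Lambda):\ \M\mapsto\M_\Lambda^0,
\end{equation}
which preserves Witt classes. We need two instances of it.

First, let $\Delta\in\E\bt\E$ be the canonical algebra with $(\E\bt\E)_\Delta=\E$. If $\M_i$ is a minimal extension of $\B_i$, then $\M_1\boxdot\M_2=(\M_1\bt\M_2)^0_\Delta$ is a minimal extension of $\B_1\bt_\E\B_2=(\B_1\bt\B_2)_\Delta$. This defines the group law of $\Mext(\E)=\pi_0\uuMext(\E)$, whose zero is $\Z(\E)$.

Second, for a subgroup $H\subset G$ containing $t$, the algebra of functions on $G/H$ gives a \emph{restriction} homomorphism $\Mext(\Rep(G,t))\to\Mext(\Rep(H,t))$. For $H=\langle t\rangle$ we denote this algebra by $R$. The corresponding restriction
\[
w:\Mext(\Rep(G,t))\to\Mext(\sVect)
\]
is the central charge homomorphism.

Let $W(\E)$ be the Witt group of categories non-degenerate over $\E$, and let $W=W(\Vect)$. We use the following results. The last two are needed only in Section~\ref{sect obstruction}.
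\begin{enumerate}
\item[(W1)] A non-degenerate category is Witt trivial if and only if it is the center of a fusion category \cite{DMNO}.
\item[(W2)] The group $\Mext(\sVect)\cong\ZZ_{16}$ is generated by any Ising category, and it maps isomorphically onto the kernel of $W\to W(\sVect)$ \cite[Proposition 5.14]{DNO}, \cite{LKW}.
\item[(W3)] A category $\B$ has a minimal extension if and only if $[\B]$ lies in the image of $W\to W(\E)$. It has a Witt trivial one if and only if $[\B]=0$. See \cite{OY} and \cite[Section 3]{JOY}.
\item[(W4)] The homomorphism $W\to W(\sVect)$ is surjective \cite{JR}.
\end{enumerate}

\subsection{Module $2$-categories}\label{prelim modules}

Let $\bV$ be the $(2,1)$-category of small additive idempotent complete $\kk$-linear categories. It is presentably symmetric monoidal under the completed tensor product $\bt$, see \cite{DT}. On finite semisimple module categories over fusion categories, its relative tensor product is the one of \cite{ENO}. For an algebra $\A$ in $\bV$, let $\Mod(\A)$ be the $(2,1)$-category of right $\A$-modules in $\bV$.

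Let $\PrL$ be the symmetric monoidal $\infty$-category of presentable $\infty$-categories and colimit preserving functors. We recall three facts from \cite[Sections 4.8.4 and 4.8.5]{L}, valid over any presentably symmetric monoidal base. The assignment $\A\mapsto\Mod(\A)$ is symmetric monoidal and commutes with base change. As a functor to pointed module categories, it is left adjoint to taking endomorphisms of the distinguished object. Linear colimit preserving functors $\Mod(\A)\to\Mod(\A')$ are given by bimodules.

In particular, $\Mod(\B)$ is an algebra in $\PrL$ for a braided fusion category $\B$. Let
\[
\bM(\B)=\{\text{left $\Mod(\B)$-modules in }\PrL\}.
\]
The endomorphism category of the identity functor of $\Mod(\A)$ is $\Z(\A)$. So, by the adjunction above, an extension of the $\bV$-action on $\Mod(\A)$ to a $\Mod(\B)$-action is the same as a braided tensor functor $\varphi:\B\to\Z(\A)$. We denote the resulting object of $\bM(\B)$ by $(\A,\varphi)$.

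If $\B$ is non-degenerate over $\E$, then $\Mod(\B)$ is an algebra in the symmetric monoidal category $\bM(\E)$, and $\bM(\B)$ is its category of modules. Hence $\bM(\E)$ acts on $\bM(\B)$, and there are $\bM(\E)$-bilinear products
\begin{equation}\label{product M}
\bM(\B_1)\times\bM(\B_2)\to\bM(\B_1\bt_\E\B_2).
\end{equation}
These structures are functorial in $\E,\B_1,\B_2$. They supply all the higher coherence data used below.

An invertible bimodule $\N\in\bV$ over fusion categories $\A,\A'$ is automatically finite semisimple. Indeed, invertibility implies that $\id_\N$ is a direct summand of a module functor factoring through $(\A')^{\oplus r}$ for some $r$. So every object and every morphism of $\N$ is a retract of one coming from a fixed finite semisimple category. It follows that the objects $\Mod(\A)$, with $\A$ fusion, and their equivalences in $\bM(\Vect)$ form the Brauer--Picard $3$-groupoid $\mathbf{BrPic}$ of \cite{ENO}. Let $\mathbf{Br}$ be the $2$-groupoid of braided fusion categories. By \cite[Theorem 1.1]{ENO}, the non-empty fibers of
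\begin{equation}\label{ENO}
\Z:\mathbf{BrPic}\to\mathbf{Br}
\end{equation}
are Eilenberg--Mac Lane spaces $K(\kk^\times,3)$.

\subsection{Local systems of spectra}

A \emph{local system} on a space $X$ is a functor $\sL$ from $X$ to spectra. We put $H_n(X;\sL)=\pi_n\operatorname{colim}\sL$ and $H^n(X;\sL)=\pi_{-n}\lim\sL$. A map $Y\to X$ defines relative groups in the usual way. Let $I\sL$ be the fiberwise character dual, with $\pi_nI\sL=\Hom(\pi_{-n}\sL,\kk^\times)$. Then
\[
H^n(X,Y;I\sL)=\Hom(H_n(X,Y;\sL),\kk^\times).
\]

Suppose that $\sL$ is connective. Then $H^2(X;\sL)$ classifies torsors on $X$ under $\Omega^\infty\Sigma\sL$, and $H^2(X,Y;\sL)$ classifies such torsors together with a section over $Y$. Addition is given by the contracted product of torsors. The homotopy classes of sections of the trivial torsor form the group $H^1(X;\sL)$.

Let $K$ be the $2$-groupoid of symmetric fusion categories equivalent to $\sVect$. It is a $K(\ZZ_2,2)$, with $\pi_2$ generated by the parity automorphism of the identity functor. If $\iota$ is its fundamental class, then
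\begin{equation}\label{cohomology K}
H^2(K;\ZZ_2)=\ZZ_2\,\iota,\qquad H^3(K;\ZZ_2)=\ZZ_2\,\Sq^1\iota,\qquad H_4(K;\ZZ)=\ZZ_4.
\end{equation}
The class $\iota\,\Sq^1\iota$ has non-zero image in $H^5(K;\kk^\times)$, because $w_2\,\Sq^1w_2$ is non-zero on the oriented $5$-manifold $\mathrm{SU}(3)/\SO(3)$.

The group $\Gamma$ acts on $R$, and so on $\Rep(G,t)_R\simeq\sVect$. This action is a map
\[
\omega:B\Gamma\to K.
\]
It is the class of the central extension $G\to\Gamma$, so its fiber is $BG$. Local systems on $K$ will be pulled back along $\omega$ without change of notation.

\subsection{Spin-$G$ bordism}

The Thom spectra of the fibers of $w_2:B\SO\to K$ form a local system $\sM$ on $K$, with fiber $M\Spin$ and colimit $M\SO$. Spin-$G$ structures are classified by $B\SO\times_KB\Gamma$. So the Pontryagin--Thom construction gives
\[
\Omega_n^{G,t}=H_n(B\Gamma;\sM),\qquad\Omega(G,t)=H_4(K,B\Gamma;\sM).
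\]
In degrees $0,\dots,4$ the groups $\Omega^{\Spin}_*$ are $\ZZ,\ZZ_2,\ZZ_2,0,\ZZ$, and the groups $\Omega^{\SO}_*$ are $\ZZ,0,0,0,\ZZ$. The generators in degree $4$ are, respectively, the K3 surface, of signature $-16$, and $\CP$. The unit map $\Sph\to M\Spin$ is an isomorphism on $\pi_n$ for $n\leq2$. There is an exact sequence
\begin{equation}\label{relative sequence}
\Omega_4^{G,t}\xrightarrow{\ \sign\ }\ZZ\xrightarrow{\ [\CP]\ }\Omega(G,t)\to\Omega_3^{G,t}\to0.
\end{equation}
Let $\sigma(G,t)$ be the positive generator of the image of $\sign$. It divides $16$ and is the order of $[\CP]$ in $\Omega(G,t)$.

Put $\sQ=\tau_{\leq2}\sM$ and $\Ptop=\Sigma^2I\sQ$. The fiber of $\Ptop$ is $\sJ=\Sigma^2I(\tau_{\leq2}\Sph)$, the connective cover of $\Sigma^2I\Sph$. Its non-zero homotopy groups are $\ZZ_2,\ZZ_2,\kk^\times$ in degrees $0,1,2$.

\begin{lemma}\label{top groups}
We have $H^1(K;\Ptop)=0$ and
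\begin{align*}
H^2(K;\Ptop)&=\Hom(\Omega_4^{\SO}/\ZZ[\mathrm{K3}],\kk^\times)\cong\ZZ_{16},\\
H^2(B\Gamma;\Ptop)&=\Hom(\Omega_4^{G,t}/\ZZ[\mathrm{K3}],\kk^\times),\\
H^2(K,B\Gamma;\Ptop)&=\Hom(\Omega(G,t),\kk^\times).
\end{align*}
\end{lemma}

\begin{proof}
The fiber of $\sM\to\sQ$ is $\tau_{\geq4}\sM$. So for a connected space $X$ over $K$ we have $H_3(X;\sQ)=H_3(X;\sM)$, and $H_4(X;\sQ)$ is the cokernel of $\Omega_4^{\Spin}\to H_4(X;\sM)$. The pair $(K,B\Gamma)$ has no homology in degree $0$. Hence $H_n(K,B\Gamma;\tau_{\geq4}\sM)=0$ for $n\leq4$, and $H_4(K,B\Gamma;\sQ)=\Omega(G,t)$. The lemma follows by taking characters.
\end{proof}

\section{Descent for minimal extensions}\label{sect descent}

\subsection{The $3$-groupoid $\bT(\B)$}

Let $\B$ be non-degenerate over a symmetric fusion category $\E$. Define $\bT(\B)$ to be the groupoid formed by those objects $(\A,\varphi)$ of $\bM(\B)$ for which $\A$ is a fusion category and $\varphi:\B\to\Z(\A)$ is a minimal extension, and by all equivalences between them.

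\begin{proposition}\label{T basic}
\begin{enumerate}
\item[(a)] The image of the map $\Z:\bT(\B)\to\uuMext(\B)$ consists of the Witt trivial extensions. Its non-empty fibers are $K(\kk^\times,3)$.
\item[(b)] For a connected \'etale algebra $\Lambda\in\E$, base change maps $\bT(\B)$ to $\bT(\B_\Lambda)$ and covers \eqref{condense}.
\item[(c)] The product \eqref{product M} maps $\bT(\B_1)\times\bT(\B_2)$ to $\bT(\B_1\bt_\E\B_2)$ and covers $\boxdot$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Section~\ref{prelim modules} we have $\bT(\B)=\mathbf{BrPic}\times_{\mathbf{Br}}\uuMext(\B)$. So (a) follows from \eqref{ENO} and (W1).

The base change of $\Mod(\A)$ is the category of modules over the multifusion category $\A\bt_\E\E_\Lambda=\A_{\varphi(\Lambda)}$. Schauenburg's theorem \cite[Corollary 4.5]{S} gives
\begin{equation}\label{Schauenburg}
\Z(\A_{\varphi(\Lambda)})\simeq\Z(\A)^0_{\varphi(\Lambda)},
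\end{equation}
and the functor from $\B_\Lambda$ to this category is induced by $\varphi$. This much holds for any braided tensor functor $\varphi$. If $\varphi$ is fully faithful, then $\varphi(\Lambda)$ is connected. Then $\A_{\varphi(\Lambda)}$ is indecomposable, and so is Morita equivalent to a fusion category. This proves (b). Part (c) is (b) applied to $\B_1\bt\B_2$ and $\Delta$.
\end{proof}

Thus $\bT(\E)$ is symmetric monoidal, it acts on $\bT(\B)$, and the product in (c) is $\bT(\E)$-bilinear.

\subsection{The descent theorem}

Let $\E=\Rep(G,t)$ and $\cS=\E_R$.

\begin{lemma}\label{affine}
Base change is a symmetric monoidal equivalence $\bM(\E)\to\bM(\cS)^{h\Gamma}$.
\end{lemma}

\begin{proof}
De-equivariantization is an equivalence $\Mod(\Rep(\Gamma))\simeq\bV^{h\Gamma}$ \cite[Section 4.1]{DGNO}. It is symmetric monoidal, being the base change along the fiber functor, and it sends $\E$ to $\cS$. Passing to modules we get
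\begin{equation}\label{first descent}
\Mod(\E)\simeq\Mod(\cS)^{h\Gamma}.
\end{equation}

The functor in the lemma has the right adjoint $\mathfrak n\mapsto\mathfrak n^{h\Gamma}$. In $\PrL$, and hence in categories of modules in $\PrL$, limits over $B\Gamma$ canonically coincide with colimits \cite[Example 4.3.11]{HL}. So this right adjoint preserves colimits and commutes with tensoring by objects of $\bM(\E)$. By \eqref{first descent}, the unit
\[
\m\to\big(\m\ot_{\Mod(\E)}\Mod(\cS)\big)^{h\Gamma}\simeq\m\ot_{\Mod(\E)}\Mod(\cS)^{h\Gamma}
\]
is an equivalence.

Every object of $\bM(\cS)^{h\Gamma}$ is a colimit of free objects $\prod_\Gamma\Mod(\cS)\ot\mathfrak x$ with $\mathfrak x\in\PrL$. It is therefore enough to check the counit on these. There it is obtained from the Galois map $\cS\bt_\E\cS\to\prod_\Gamma\cS$ by applying $\Mod(-)\ot\mathfrak x$. The Galois map is an equivalence because $R\ot R\cong\prod_\Gamma R$.
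\end{proof}

\begin{proposition}\label{descent}
Let $\B$ be non-degenerate over $\E$. Then base change is an equivalence $\bT(\B)\simeq\bT(\B_R)^{h\Gamma}$, compatible with products.
\end{proposition}

\begin{proof}
Taking modules over $\Mod(\B)$ in Lemma~\ref{affine} gives an equivalence $\bM(\B)\simeq\bM(\B_R)^{h\Gamma}$ compatible with products. By Proposition~\ref{T basic}(b) it sends $\bT(\B)$ into $\bT(\B_R)^{h\Gamma}$. It remains to show that an object $\m\in\bM(\B)$ lies in $\bT(\B)$ whenever its base change is some $(\A_e,\varphi_e)\in\bT(\B_R)$.

The action of $\Gamma$ on the $\bV$-module $\Mod(\A_e)$ is a monoidal $2$-functor $g\mapsto\A_g$ to invertible $\A_e$-bimodules. The forgetful functor $\m=\Mod(\A_e)^{h\Gamma}\to\Mod(\A_e)$ is monadic, and its monad is the tensor product over $\A_e$ with $\A=\bigoplus_g\A_g$. Thus $\m=\Mod(\A)$. Here $\A$ is the $\Gamma$-graded extension of $\A_e$ given by \cite[Theorem 7.7]{ENO}, so it is a fusion category. Write $\m=(\A,\varphi)$.

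By \eqref{Schauenburg}, the functor $\B_R\to\Z(\A)^0_{\varphi(R)}$ induced by $\varphi$ is equivalent to $\varphi_e$, so it is fully faithful. Applying this to free modules, we see that
\[
\Hom(\mathbf 1,X\ot R)\to\Hom(\mathbf 1,\varphi(X\ot R))
\]
is bijective for all $X\in\B$. Since $X$ is a direct summand of $X\ot R$, the map $\Hom(\mathbf 1,X)\to\Hom(\mathbf 1,\varphi(X))$ is also bijective. By rigidity, $\varphi$ is fully faithful. Finally,
\[
\FPdim(\Z(\A))=|\Gamma|^2\FPdim(\Z(\A_e))=2|\Gamma|^2\FPdim(\B_R)=\FPdim(\B)\FPdim(\E).\qedhere
\]
\end{proof}

\subsection{Categories non-degenerate over $\sVect$}

For $\cS\in K$ let $\sP_\cS$ be the connective spectrum of invertible objects of $\Mod(\cS)$, that is, the $2$-categorical Picard group of $\cS$. These spectra form a local system $\sP$ on $K$. By (W2) and Proposition~\ref{T basic}(a), the space $\bT(\cS)$ is connected. So it is the component of the unit object of $\bM(\cS)$, and
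\[
\bT(\cS)=\Omega^\infty\Sigma\sP_\cS.
\]
The next statement refines the torsor theorem of \cite{LKW}. The construction $\U$ in its proof is taken from there.

\begin{proposition}\label{torsor}
Let $\B$ be non-degenerate over $\cS\in K$. If $\bT(\B)$ is non-empty, then it is a torsor under $\bT(\cS)$.
\end{proposition}

\begin{proof}
Let $(\A,\varphi)\in\bT(\B)$ and $\M=\Z(\A)$. The product with $(\A,\varphi)$ is a map $\bT(\cS)\to\bT(\B)$. It is the identity on $\pi_3=\kk^\times$, and it covers
\[
\Phi:\uuMext(\cS)\to\uuMext(\B):\ \D\mapsto\M\boxdot\D.
\]
By Proposition~\ref{T basic}(a), it suffices to prove that all Witt trivial minimal extensions of $\B$ are equivalent, and that $\Phi$ is bijective on $\pi_1$ and $\pi_2$ at $\D=\Z(\cS)$.

The group $\pi_2(\uuMext(\B),\M)$ consists of the tensor automorphisms of $\id_\M$ that are trivial on $\B$. These are the squared braidings with invertible objects of the centralizer of $\B$, which is $\cS$. The same description holds for $\uuMext(\cS)$ and is respected by $\Phi$. So $\Phi$ is bijective on $\pi_2$.

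Let $L=\bigoplus_XX^*\bt X$ be the canonical connected \'etale algebra in $\B^\rev\bt\B$, where $X$ runs over the simple objects of $\B$. For $\M'\in\uuMext(\B)$ put
\[
\U(\M')=(\M^\rev\bt\M')^0_L.
\]
This category has dimension $4$ and contains $\cS$ through the second factor. So it is a minimal extension of $\cS$, of Witt class $[\M']-[\M]$. Its Lagrangian algebras are the Lagrangian algebras $L'\in\M^\rev\bt\M'$ equipped with an embedding $L\to L'$.

We claim that their isomorphism classes are in natural bijection with those of equivalences $\M\to\M'$ in $\uuMext(\B)$. A braided equivalence $\alpha:\M\to\M'$ has a graph $L_\alpha=\bigoplus_YY^*\bt\alpha(Y)$, where $Y$ runs over the simple objects of $\M$. It is a Lagrangian algebra. Algebra isomorphisms between graphs are tensor isomorphisms between the functors, and embeddings $L\to L_\alpha$ are identifications of $\alpha|_\B$ with the embedding $\B\to\M'$. So we only need to see that every $L'\supset L$ is a graph. Let $Y\bt\mathbf 1\subset L'$ be simple. The free $L$-module on $Y\bt\mathbf 1$ is simple, so it embeds into $L'$ and is local. Hence $Y$ centralizes $\B$, that is, $Y\in\cS$. As $\cS$ has no non-trivial connected \'etale algebras, $L'\cap\M^\rev=\mathbf 1$. In the same way $L'\cap\M'=\mathbf 1$. By \cite[Theorem 3.6]{DNO}, a Lagrangian algebra with these two properties is the graph of a braided equivalence. This proves the claim.

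If $\M'$ is Witt trivial, then $\U(\M')\simeq\Z(\cS)$ by (W2). This category has a Lagrangian algebra, so $\M'\simeq\M$ in $\uuMext(\B)$.

Finally, consider in $\M^\rev\bt\M\bt\D$ the algebra $L$ in the first two factors and the algebra $\Delta$ in the last two. They centralize each other. Taking local modules over them in either order gives equivalences
\[
\U(\M\boxdot\D)\simeq\U(\M)\boxdot\D\simeq\D,
\]
natural in $\D$. Take $\D=\Z(\cS)$. It has exactly two Lagrangian algebras, and the group $\pi_1(\uuMext(\cS),\D)=\ZZ_2$ interchanges them. By the claim, this group acts simply transitively, through $\Phi$, on the classes of equivalences $\M\to\M\boxdot\D$. So $\Phi$ is bijective on $\pi_1$.
\end{proof}

\section{The bordism formula}\label{sect bordism}

\subsection{The Picard spectrum of $\sVect$ as a local system}

The following lemma is well known; cf.\ \cite{FST}.

\begin{lemma}\label{fiber}
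The spectrum $\sP_{\sVect}$ is equivalent to $\sJ$.
\end{lemma}

\begin{proof}
We have $\pi_0=\ZZ_2$, generated by the category of modules over the Clifford algebra $\mathrm{Cl}_1$. Also $\pi_1=\ZZ_2$, generated by the odd line, and $\pi_2=\kk^\times$. Multiplication by $\eta\in\pi_1\Sph$ sends an invertible object to its self-symmetry. For the odd line this is $-1$. The symmetry of $\mathrm{Cl}_1\ot\mathrm{Cl}_1$ exchanges the two odd generators. So it interchanges the two simple supermodules, and it is given by the odd line. Thus $\eta$ acts injectively on $\pi_0$ and $\pi_1$.

The identity of $\kk^\times$ defines a map $\sP_{\sVect}\to\Sigma^2I\Sph$, which factors through $\sJ$ and is bijective on $\pi_2$. It commutes with $\eta$, so it is injective, and hence bijective, on $\pi_1$ and $\pi_0$.
\end{proof}

Let $\C$ be a non-degenerate category with $\bT(\C\bt\sVect)\neq\varnothing$. By Proposition~\ref{torsor}, the spaces $\bT(\C\bt\cS)$, $\cS\in K$, form a torsor $\bT_\C$ on $K$. It has a class $[\bT_\C]\in H^2(K;\sP)$. An Ising category $\I$ is an example of such a $\C$, since $\I\bt\sVect\subset\I\bt\I^\rev\simeq\Z(\I)$.

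We now compare the algebraic and topological twists of $\sJ$. Such twists are also studied in \cite[Appendix A]{DYY2}. In the argument below there are two candidates for $\sP$, and the torsor $\bT_\I$ excludes one of them.

\begin{proposition}\label{comparison}
The local systems $\sP$ and $\Ptop$ on $K$ are equivalent. The class $[\bT_\I]$ generates $H^2(K;\sP)\cong\ZZ_{16}$.
\end{proposition}

\begin{proof}
Fix a map $S^2\to K$ generating $\pi_2$. Call a local system $\sL$ on $K$ with fiber $\sJ$ \emph{odd} if its restriction to $S^2$ is not constant. Let
\[
e_\sL:H^2(K;\sL)\to H^2(K;\pi_0\sL)=\ZZ_2\,\iota
\]
be the map induced by truncation. Equivalently, it is the restriction to $H^2(S^2;\sL)=\ZZ_2$.

\emph{Step 1. Up to equivalence there are at most two odd local systems.} Since $\sJ$ is connective, $\mathrm{Map}(\sJ,\sJ)=\mathrm{Map}(\sJ,\Sigma^2I\Sph)$. This space has $\pi_i=\Hom(\pi_{2-i}\sJ,\kk^\times)$. So the universal cover $Y$ of $B\mathrm{Aut}(\sJ)$ has $\pi_2=\pi_3=\ZZ_2$ and no other homotopy groups. An odd local system is classified by a map $K\to Y$ lifting the equivalence $K\to\tau_{\leq2}Y$. There are at most $|H^3(K;\ZZ_2)|=2$ homotopy classes of lifts.

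\emph{Step 2. The system $\Ptop$ is odd and $e_{\Ptop}\neq0$.} The group $H^{-1}(S^2;\Ptop)$ is dual to $H_1(S^2;\sQ)=H_1(K;\sM)=\Omega_1^{\SO}=0$. For a constant system it would contain $\pi_1\sJ$. So $\Ptop$ is odd.

Let $\sL_1=\tau_{\leq1}\Ptop$, and write $\Ptop$ as the fiber of a map $\kappa:\sL_1\to\Sigma^3H\kk^\times$. There is an exact sequence
\[
H^4(K;\kk^\times)\to H^2(K;\Ptop)\to H^2(K;\sL_1)\xrightarrow{\kappa_*}H^5(K;\kk^\times).
\]
By \eqref{cohomology K}, the first group has order $4$, and the third has order at most $|H^2(K;\ZZ_2)|\cdot|H^3(K;\ZZ_2)|=4$. The second has order $16$ by Lemma~\ref{top groups}. Hence $\kappa_*=0$, and $H^2(K;\sL_1)$ has order $4$ and maps onto $H^2(K;\ZZ_2)$. So $e_{\Ptop}\neq0$.

\emph{Step 3. There is an odd system $\sL$ with $e_\sL=0$.} Let $\kappa'$ be the composition
\[
\sL_1\to H\ZZ_2\xrightarrow{\ \cup\,\Sq^1\iota\ }\Sigma^3H\ZZ_2\to\Sigma^3H\kk^\times,
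\]
and let $\sL$ be the fiber of $\kappa+\kappa'$. The map $\kappa'$ is null over $S^2$, so $\sL$ has fiber $\sJ$ and is odd. If $y\in H^2(K;\sL_1)$ maps to $\iota$, then $(\kappa+\kappa')_*y=\kappa'_*y$ is the image of $\iota\,\Sq^1\iota$ in $H^5(K;\kk^\times)$, which is non-zero. So $y$ does not lift to $H^2(K;\sL)$.

\emph{Step 4. The system $\sP$ is odd and $e_\sP[\bT_\I]\neq0$.} The fiber of $\sP$ is $\sJ$ by Lemma~\ref{fiber}. The loop space of $\Omega^\infty\sP_\cS$ is the groupoid of invertible objects of $\cS$. The generator of $\pi_2K$ acts on this groupoid by the parity automorphism, which is $-1$ on the odd line $f$. So $\sP$ is odd.

For $(\A,\varphi)\in\bT(\I\bt\cS)$, the centralizer $\D$ of $\I$ in $\Z(\A)$ is a minimal extension of $\cS$ of Witt class $-[\I]$. So it is an Ising category. A section of $\bT_\I$ over $S^2$ would give a tensor automorphism of $\id_\D$ equal to $-1$ on $f$. There is no such automorphism, because the non-invertible simple object $X$ of $\D$ satisfies $X\ot X=\mathbf 1\oplus f$. Hence $e_\sP[\bT_\I]\neq0$.

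By Steps 1--3, $\Ptop$ is the only odd system with $e\neq0$. By Step 4, $\sP\simeq\Ptop$. An element of $\ZZ_{16}$ with non-zero image in $\ZZ_2$ is a generator.
\end{proof}

We fix an equivalence $\sP\simeq\Ptop$ once and for all.

\subsection{The group of minimal extensions}

\begin{theorem}\label{main}
For every finite group $G$ and central element $t\in G$ of order $2$ there is a group isomorphism
\[
\Mext(\Rep(G,t))\cong\Hom(\Omega(G,t),\,\kk^\times).
\]
These isomorphisms commute with restriction to subgroups containing $t$.
\end{theorem}

\begin{proof}
Let $\E=\Rep(G,t)$. By Lemma~\ref{top groups} and Proposition~\ref{comparison}, it is enough to construct an isomorphism
\[
\Theta:\Mext(\E)\to H^2(K,B\Gamma;\sP)
\]
commuting with restriction.

Let $\Pi$ be the set of equivalence classes of pairs $(\C,\m)$, where $\C$ is non-degenerate and $\m=(\A,\varphi)\in\bT(\C\bt\E)$. It is a commutative monoid under the product of Proposition~\ref{T basic}(c). We define two homomorphisms on $\Pi$.

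Since $\C$ is non-degenerate, $\Z(\A)=\C\bt\D$, where $\D$ is the centralizer of $\C$. This $\D$ is a minimal extension of $\E$. Put $d(\C,\m)=\D$. By Proposition~\ref{T basic}(c), the map $d:\Pi\to\Mext(\E)$ is a homomorphism. It is surjective because $\Z(\D)\simeq\D^\rev\bt\D$.

By Proposition~\ref{descent}, the object $\m$ is the same as a section of $\bT_\C$ over $B\Gamma$. In particular, $\bT_\C$ is non-empty, and so is a torsor on $K$. Let $h(\C,\m)\in H^2(K,B\Gamma;\sP)$ be the class of this torsor with this section. The bilinear product $\bT_{\C_1}\times\bT_{\C_2}\to\bT_{\C_1\bt\C_2}$ identifies its target with the contracted product, and descent is compatible with products. So $h$ is a homomorphism.

Suppose that $d(\C,\m)=0$. Then $\C$ is Witt trivial, say $\C=\Z(\F)$. The fusion category $\F\bt\E$ defines an object of $\bT(\C\bt\E)$ with the same image $\C\bt\Z(\E)$ in $\uuMext(\C\bt\E)$ as $\m$. By Proposition~\ref{T basic}(a), this object is equivalent to $\m$. The corresponding section over $B\Gamma$ is pulled back from the section $\cS\mapsto\F\bt\cS$ over $K$. Hence $h(\C,\m)=0$.

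Now let $p,p'\in\Pi$ satisfy $d(p)=d(p')$. Choose $q$ with $d(q)=-d(p)$. Then $h(p)+h(q)=0=h(p')+h(q)$. Therefore $h=\Theta\circ d$ for a unique homomorphism $\Theta$. It commutes with restriction, by Proposition~\ref{T basic}(b) and the transitivity of base change.

For $G=\langle t\rangle$ we obtain
\[
\Theta_0:\Mext(\sVect)\to H^2(K,\mathrm{pt};\sP)=H^2(K;\sP):\ \D\mapsto[\bT_{\D^\rev}].
\]
By (W2) and Proposition~\ref{comparison}, $\Theta_0$ is an isomorphism.

We return to general $G$. An element of $H^2(K,B\Gamma;\sP)$ is a torsor on $K$ with a section over $B\Gamma$. The torsor is equivalent to some $\bT_\C$, since $\Theta_0$ is surjective. The section comes from $\bT(\C\bt\E)$ by Proposition~\ref{descent}. So $\Theta$ is surjective.

Let $\Theta(\D)=0$. Then $\Theta_0(w(\D))=0$, so $w(\D)=0$ and $\D$ is Witt trivial. Thus $\D=d(\Vect,\m)$ for some $\m\in\bT(\E)$. By Proposition~\ref{descent}, $\pi_0\bT(\E)=H^1(B\Gamma;\sP)$. The class $h(\Vect,\m)$ is the image of $\m$ under the second map in the exact sequence
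\[
H^1(K;\sP)\to H^1(B\Gamma;\sP)\to H^2(K,B\Gamma;\sP).
\]
The first group vanishes by Lemma~\ref{top groups}. So $\m$ is the unit object and $\D\simeq\Z(\E)$. Thus $\Theta$ is injective.
\end{proof}

\begin{corollary}\label{charge}
The kernel of $w:\Mext(\Rep(G,t))\to\ZZ_{16}$ is isomorphic to $\Hom(\Omega_3^{G,t},\kk^\times)$. The image of $w$ has order $\sigma(G,t)$.
\end{corollary}

\begin{proof}
The map $w$ is dual to $\ZZ_{16}=\Omega(\langle t\rangle,t)\to\Omega(G,t)$, which sends a generator to $[\CP]$. Now use \eqref{relative sequence}.
\end{proof}

\begin{remark}
Let $\kk=\mathbb C$, let $\sX$ be the spin-$G$ bordism spectrum, and let $I_\ZZ$ be the Anderson dual of the sphere. The group of invertible phases in \cite{FH} is $[\sX,\Sigma^4I_\ZZ]$. The cofiber of $\sX\to M\SO$ has finite homotopy groups, and $[M\SO,\Sigma^5I_\ZZ]=0$. So Theorem~\ref{main} gives an exact sequence
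\[
0\to\ZZ=[M\SO,\Sigma^4I_\ZZ]\to[\sX,\Sigma^4I_\ZZ]\to\Mext(\Rep(G,t))\to0.
\]
The subgroup $\ZZ$ is generated by the $E_8$ phase. This is the agreement between \cite{FH} and \cite{LKW} mentioned in the introduction.
\end{remark}

\subsection{The obstruction to the existence of a minimal extension}\label{sect obstruction}

Let $\E=\Rep(G,t)$, and let $W^0(\E)$ be the kernel of $W(\E)\to W(\sVect):[\B]\mapsto[\B_R]$. Suppose that $[\B]\in W^0(\E)$. By (W3) and Proposition~\ref{torsor}, the space $\bT(\B_R)$ with its $\Gamma$-action is a torsor on $B\Gamma$. Denote its class by $o(\B)\in H^2(B\Gamma;\sP)$.

To realize a given class, we trivialize it on an extension of $\Gamma$. This device is known in physics as symmetry extension \cite{WWW,DYY1}.

\begin{proposition}\label{o iso}
The assignment $\B\mapsto o(\B)$ induces a group isomorphism $W^0(\E)\cong H^2(B\Gamma;\sP)$.
\end{proposition}

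\begin{proof}
By Proposition~\ref{T basic}(c), $o$ is additive with respect to $\bt_\E$. By Proposition~\ref{descent}, $o(\B)=0$ if and only if $\bT(\B)\neq\varnothing$. By (W3) this means that $[\B]=0$. So $o$ induces an injective homomorphism on $W^0(\E)$.

Let $T$ be a torsor on $B\Gamma$. The group $H^2(B\Gamma;\sP)$ has a filtration whose factors are subquotients of $H^2(\Gamma,\ZZ_2)$, $H^3(\Gamma,\ZZ_2)$, and $H^4(\Gamma,\kk^\times)\cong H^4(\Gamma,\mathbb Q/\ZZ)$. A cohomology class of degree at least $2$ with torsion coefficients vanishes on a free profinite group mapping onto $\Gamma$, and hence on some finite quotient of that group. Applying this three times, we find a surjection of finite groups $\Gamma'\to\Gamma$ such that $T$ has a section $s$ over $B\Gamma'$. Let $N$ be its kernel.

For $x\in B\Gamma$ let $\cS=\omega(x)$, and let $F_x\simeq BN$ be the fiber of $B\Gamma'\to B\Gamma$. For $\tau\in T_x$, the difference $\tau-s$ is a map $F_x\to\bT(\cS)\subset\bM(\cS)$. Let $\m_\tau\in\bM(\cS)$ be its colimit, which is also its limit. The map $\tau\mapsto\m_\tau$ is natural in $x$. It is $\bT(\cS)$-equivariant because tensor products preserve colimits. As in the proof of Proposition~\ref{descent}, $\m_\tau=(\A,\varphi)$, where $\A$ is an $N$-graded extension of $\cS$. The functor $\varphi$ lifts the inclusion $\cS\subset\A$, so it is fully faithful.

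Let $\mathbf X(\cS)\subset\bM(\cS)$ be the groupoid of all $(\A,\varphi)$ with $\A$ fusion and $\varphi$ fully faithful. Sending $(\A,\varphi)$ to the centralizer of $\cS$ in $\Z(\A)$ defines a map from $\mathbf X(\cS)$ to the groupoid of categories non-degenerate over $\cS$. This identifies $\mathbf X(\cS)$, equivariantly for $\bT(\cS)$, with the total space of the family $\B\mapsto\bT(\B)$. Since $T_x/\bT(\cS)$ is a point, the equivariant map $T_x\to\mathbf X(\cS)$ determines a category $\B_x$ and an equivariant map $T_x\to\bT(\B_x)$, both natural in $x$. The latter is a map of torsors, so it is an equivalence.

The family $\B_x$ is a braided fusion category with an action of $\Gamma$ extending the given action on its symmetric center $\cS$. Its equivariantization $\B$ is non-degenerate over $\cS^\Gamma=\E$ \cite[Section 4.2]{DGNO}, and $o(\B)=[T]$.
\end{proof}

\begin{theorem}\label{Witt}
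Let $\E=\Rep(G,t)$. The group $W(\E)$ is the pushout of
\[
W\longleftarrow\ZZ_{16}\longrightarrow\Hom(\Omega_4^{G,t}/\ZZ[\mathrm{K3}],\,\kk^\times).
\]
Here a generator of $\ZZ_{16}$ maps to the class of an Ising category on the left, and to $\zeta^{\sign}$ on the right, for a primitive $16$th root of unity $\zeta$. There is an exact sequence
\[
0\to\Hom(\Omega_3^{G,t},\kk^\times)\to\Mext(\E)\to W\to W(\E)\to\Hom(\Tors\Omega_4^{G,t},\kk^\times)\to0.
\]
\end{theorem}

\begin{proof}
By (W2) and (W4), the composition $W\to W(\E)\to W(\sVect)$ is surjective with kernel $\ZZ_{16}$. So $W(\E)$ is the pushout of $W\leftarrow\ZZ_{16}\to W^0(\E)$. We have $o(\I\bt\E)=\omega^*[\bT_\I]$. The first statement now follows from Propositions~\ref{comparison} and~\ref{o iso} and Lemma~\ref{top groups}.

The kernel of $W\to W(\E)$ is therefore the subgroup of order $\sigma(G,t)$ in $\ZZ_{16}$. Together with Corollary~\ref{charge}, this gives exactness at the first three terms. The cokernel of $W\to W(\E)$ is dual to the kernel of $\sign:\Omega_4^{G,t}/\ZZ[\mathrm{K3}]\to\ZZ_{16}$, which is isomorphic to the kernel of $\sign:\Omega_4^{G,t}\to\ZZ$. This is the torsion subgroup, since $\Omega_4^{G,t}$ has rank $1$.
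\end{proof}

By (W3) we obtain the following criterion.

\begin{corollary}
Every braided fusion category with symmetric center $\Rep(G,t)$ has a minimal extension if and only if $\Omega_4^{G,t}$ is torsion free.
\end{corollary}

\section{Pointed super-Tannakian categories}\label{sect pointed}

\subsection{Reduction to cyclic factors}

Let $A$ be a finite abelian group and let $t\in A$ have order $2$. By \cite[Corollary 4.2]{N}, the odd part $A_{\mathrm{odd}}$ of $A$ contributes the direct factor $H^3(A_{\mathrm{odd}},\kk^\times)$ to $\Mext(\Rep(A,t))$. So we assume that $A$ is a $2$-group. An element of order $2$ lies in a cyclic direct factor, so we can write
\begin{equation}\label{A}
A=\ZZ_{N_0}\times\ZZ_{N_1}\times\dots\times\ZZ_{N_r},\qquad t\in\ZZ_{N_0},
\end{equation}
where all $N_i\geq2$ are powers of $2$. Put $N_{ij}=\gcd(N_i,N_j)$ and $N_{ijk}=\gcd(N_i,N_j,N_k)$.

Let $\sX$ be the spin-$\ZZ_{N_0}$ bordism spectrum, and let $A'=\ZZ_{N_1}\times\dots\times\ZZ_{N_r}$. The spin-$A$ bordism spectrum is $\sX\wedge BA'_+\simeq\sX\vee(\sX\wedge BA')$, and its map to $M\SO$ factors through the projection to $\sX$. Stably, $BA'$ is the wedge of the smash products of its factors over the non-empty subsets of $\{1,\dots,r\}$. Hence
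\begin{equation}\label{splitting}
\Omega(A,t)\cong\Omega(\ZZ_{N_0},t)\oplus\bigoplus_{\varnothing\neq J\subset\{1,\dots,r\}}\pi_3\Big(\sX\wedge\bigwedge_{j\in J}B\ZZ_{N_j}\Big).
\end{equation}

\begin{lemma}\label{low groups}
We have $\pi_0\sX=\ZZ$ and $\pi_1\sX=\ZZ_{N_0}$, and the image of $\eta$ in $\pi_1\sX$ has order $2$. If $N_0\geq4$, then $\pi_2\sX=0$.
\end{lemma}

\begin{proof}
For $N_0=2$ we have $\sX=M\Spin$. Let $N_0\geq4$, and consider the spectral sequence $E^2_{p,q}=H_p(\ZZ_{N_0/2},\Omega_q^{\Spin})\Rightarrow\pi_{p+q}\sX$. The differentials $d_2$ leaving the rows $q=0,1$ are dual to $\Sq^2+\omega$, after reduction modulo $2$ in the case $q=0$ \cite{T}. We have $E^2_{2,0}=0$, so $\eta$ survives and $\pi_1\sX$ has order $N_0$. This group is a quotient of $\ZZ_{N_0}$, by taking circles with given holonomy, so it is cyclic.

Let $x$ generate $H^1(\ZZ_{N_0/2},\ZZ_2)$. The class $\omega$ is non-zero, and $\omega x$ is non-zero on integral homology. So $d_2$ kills $E^2_{0,2}$ and $E^2_{1,1}$, and $\pi_2\sX=0$.
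\end{proof}

\subsection{The summands}

We use the following standard facts about the Moore spectra $\Sph/N$. If $4\mid N$, the identity of $\Sph/N$ has order $N$ and $\pi_2(\Sph/N)=\ZZ_2^2$. The identity of $\Sph/2$ has order $4$, and $\pi_2(\Sph/2)\cong\pi_1(\Sph/2\wedge\Sph/2)\cong\ZZ_4$.

Let $N\geq2$ be a power of $2$. The $3$-skeleton of $B\ZZ_N$ is a lens space. It is parallelizable, so its top cell splits off stably, and its suspension spectrum is
\begin{equation}\label{lens}
\Sigma(\Sph/N)\vee\Sigma^3\Sph.
\end{equation}
The $4$-cell is attached by an element $(\theta,N)\in\pi_2(\Sph/N)\oplus\ZZ$. Since $\Sq^2$ is non-zero on $H^2(\ZZ_N,\ZZ_2)$, the element $\theta$ projects to $\eta$ on the top cell of $\Sph/N$.

\begin{lemma}\label{one factor}
Let $U_i=\pi_3(\sX\wedge B\ZZ_{N_i})$. Then
\[
U_i\cong\begin{cases}
\ZZ_{2N_i}\times\ZZ_{N_{0i}/2}&\text{if }N_0\geq4,\\
\ZZ_{2N_i}\times\ZZ_2&\text{if }N_0=2,\ N_i\geq4,\\
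\ZZ_8&\text{if }N_0=N_i=2.
\end{cases}
\]
\end{lemma}

\begin{proof}
Put $N=N_i$ and $V=\pi_2(\sX\wedge\Sph/N)$. The cell structure gives $U_i=(V\oplus\ZZ)/\langle(\theta,N)\rangle$. There is an exact sequence
\[
0\to\pi_2\sX/N\to V\to\Ker(N:\pi_1\sX\to\pi_1\sX)\to0,
\]
in which $\theta$ maps to $\eta$.

Let $N_0\geq4$. By Lemma~\ref{low groups}, $V=\ZZ_d$ with $d=N_{0i}$, and $\theta=d/2$. So $U_i$ is the quotient of $\ZZ^2$ by $(d,0)$ and $(d/2,N)$. The invariant factors of this presentation are $d/2$ and $2N$.

Let $N_0=2$, so that $V=\pi_2(\Sph/N)$. For $N\geq4$, $\theta$ is a non-zero element of $\ZZ_2^2$, and $U_i\cong\ZZ_2\times\ZZ_{2N}$. For $N=2$, $\theta$ generates $\ZZ_4$, and $U_i\cong\ZZ_8$.
\end{proof}

\begin{lemma}\label{two factors}
Let $U_{ij}=\pi_3(\sX\wedge B\ZZ_{N_i}\wedge B\ZZ_{N_j})$. Then
\[
U_{ij}\cong\begin{cases}
\ZZ_4&\text{if }N_0=N_i=N_j=2,\\
\ZZ_{N_{ij}}\times\ZZ_{N_{0ij}}&\text{otherwise.}
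\end{cases}
\]
\end{lemma}

\begin{proof}
Put $a=N_i$ and $b=N_j$. We may assume that $a\leq b$. The cells of $B\ZZ_a\wedge B\ZZ_b$ outside the smash product of the $3$-skeleta have dimension at least $5$. So \eqref{lens} gives $U_{ij}=\pi_1(\sX\wedge\Sph/a\wedge\Sph/b)$.

If $b\geq4$, then multiplication by $b$ on $\Sph/a$ is null, so $\Sph/a\wedge\Sph/b\simeq\Sph/a\vee\Sigma(\Sph/a)$. Therefore $U_{ij}\cong(\pi_1\sX/a)\oplus\ZZ_a\cong\ZZ_{N_{0ij}}\times\ZZ_{N_{ij}}$.

If $a=b=2$, there is an extension $0\to\pi_1\sX/2\to U_{ij}\to\ZZ_2\to0$. By naturality with respect to $\Sph\to\sX$, it is the pushout of the non-split extension $\pi_1(\Sph/2\wedge\Sph/2)=\ZZ_4$ along $\pi_1\Sph\to\pi_1\sX/2$. By Lemma~\ref{low groups}, this map is bijective for $N_0=2$ and zero for $N_0\geq4$.
\end{proof}

\begin{theorem}\label{pointed}
Let $(A,t)$ be as in \eqref{A}. In the products below the indices run from $1$ to $r$.
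\begin{enumerate}
\item[(a)] If $N_0\geq4$, then $\Mext(\Rep(A,t))$ is isomorphic to
\[
\ZZ_{2N_0}\times\prod_i\big(\ZZ_{2N_i}\times\ZZ_{N_{0i}/2}\big)\times\prod_{i<j}\big(\ZZ_{N_{ij}}\times\ZZ_{N_{0ij}}\big)\times\prod_{i<j<k}\ZZ_{N_{ijk}}.
\]
\item[(b)] If $N_0=2$, then $\Mext(\Rep(A,t))$ is isomorphic to
\[
\ZZ_{16}\times\prod_iU_i\times\prod_{i<j}U_{ij}\times\prod_{i<j<k}\ZZ_{N_{ijk}}.
\]
Here $U_i=\ZZ_8$ if $N_i=2$, and $U_i=\ZZ_{2N_i}\times\ZZ_2$ otherwise. Also $U_{ij}=\ZZ_4$ if $N_i=N_j=2$, and $U_{ij}=\ZZ_{N_{ij}}\times\ZZ_2$ otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{main} to \eqref{splitting}. The dual of the first summand is $\Mext(\Rep(\ZZ_{N_0},t))$. This is $\ZZ_{16}$ for $N_0=2$, and it is $\ZZ_{2N_0}$ for $N_0\geq4$ by \cite[Section 5.1]{N}. The summands with $|J|=1,2$ are given by Lemmas~\ref{one factor} and~\ref{two factors}. By the Hurewicz theorem, the summand with $J=\{i,j,k\}$ is $\ZZ_{N_i}\ot\ZZ_{N_j}\ot\ZZ_{N_k}=\ZZ_{N_{ijk}}$, and the summands with $|J|\geq4$ vanish.
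\end{proof}

\section{Examples}\label{sect examples}

\subsection{Superperfect groups}

\begin{proposition}\label{superperfect}
Suppose that $H_1(G,\ZZ)=H_2(G,\ZZ)=0$. Then there is a natural isomorphism $\Omega(G,t)\cong H_3(G,\ZZ)$, and $\sigma(G,t)$ divides $4$. In particular,
\[
\Mext(\Rep(G,t))\cong H^3(G,\kk^\times).
\]
\end{proposition}

\begin{proof}
The relative Serre spectral sequence of the fibration $BG\to B\Gamma\to K$ shows that $H_n(K,B\Gamma;\ZZ)=0$ for $n\leq3$, and that $H_4(K,B\Gamma;\ZZ)=H_3(G,\ZZ)$. The Atiyah--Hirzebruch spectral sequence then gives $\Omega(G,t)=H_4(K,B\Gamma;\ZZ)$. The class $[\CP]$ comes from $H_4(K;\ZZ)=\ZZ_4$, so its order divides $4$.
\end{proof}

For instance, $\Mext(\Rep(SL_2(\mathbb F_5),-1))\cong\ZZ_{120}$.

\subsection{Central charges}

The homomorphism $w$ is surjective exactly when $\langle t\rangle$ is a direct factor of $G$ \cite{GVR}. By Corollary~\ref{charge}, finding its image in general is a question about signatures of $4$-manifolds with a finite spin cover. The failure of Rokhlin's theorem for such manifolds was studied by Teichner \cite{T}. The examples we need follow quickly from Proposition~\ref{superperfect}.

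\begin{lemma}\label{sigma}
\begin{enumerate}
\item[(a)] If $G_2$ is a Sylow $2$-subgroup of $G$, then $\sigma(G_2,t)=\sigma(G,t)$.
\item[(b)] If $t$ acts by $-1$ on a complex representation $V$ of $G$, then $8$ divides $\sigma(G,t)\dim V$.
\end{enumerate}
\end{lemma}

\begin{proof}
A spin-$G_2$ manifold is a spin-$G$ manifold, and a spin-$G$ manifold has a spin-$G_2$ cover of odd degree $[G:G_2]$. Both numbers in (a) are powers of $2$, so they are equal. In (b), the Dirac operator twisted by $V$ is defined on any closed spin-$G$ $4$-manifold $Y$. By the Atiyah--Singer theorem its index is $-\dim V\cdot\sign(Y)/8$.
\end{proof}

Let $Q_8$ be the quaternion group, and write $H\wr\ZZ_k=H^k\rtimes\ZZ_k$. Each group in the next statement has a unique central element $t$ of order $2$.

\begin{proposition}\label{all charges}
The image of $w:\Mext(\Rep(G,t))\to\ZZ_{16}$ has order $16$, $8$, $4$, $2$, $1$ for
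\[
G=\ZZ_2,\qquad\ZZ_4,\qquad Q_8,\qquad Q_8\wr\ZZ_2,\qquad Q_8\wr\ZZ_4,
\]
respectively.
\end{proposition}

\begin{proof}
The first case is clear. For $G=\ZZ_4$, the order of the image is divisible by $8$ by Lemma~\ref{sigma}(b), and $\Mext(\Rep(G,t))\cong\ZZ_8$.

Let $H=SL_2(\mathbb F_5)$ and $k\in\{1,2,4\}$, and put $t=(-1,\dots,-1)\in H^k$. The group $Q_8\wr\ZZ_k$ is a Sylow $2$-subgroup of $H\wr\ZZ_k$. So it is enough to show that $\sigma(H\wr\ZZ_k,t)=4/k$.

By Proposition~\ref{superperfect}, $\Omega(H,-1)=H_3(H,\ZZ)$, and the class $x$ of $\CP$ in this group satisfies $4x=0$. Likewise $\Omega(H^k,t)=H_3(H,\ZZ)^k$. By naturality with respect to the projections, the class of $\CP$ in the latter group is $(x,\dots,x)$. An inner automorphism of a group $G$ takes each spin-$G$ structure to an isomorphic one. Hence the map $\Omega(H^k,t)\to\Omega(H\wr\ZZ_k,t)$ is invariant under cyclic permutations of the factors. It follows that $[\CP]\in\Omega(H\wr\ZZ_k,t)$ is $k$ times the image of $(x,0,\dots,0)$. Its order therefore divides $4/k$.

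Conversely, $t$ acts by $-1$ on the $2k$-dimensional representation $(\mathbb C^2)^{\oplus k}$ of $H\wr\ZZ_k$. By Lemma~\ref{sigma}(b), this order is divisible by $4/k$.
\end{proof}

\begin{corollary}
Every minimal extension of the super-Tannakian category $\Rep(Q_8\wr\ZZ_4,t)$ is the Drinfeld center of a fusion category.
\end{corollary}

\begin{proof}
The homomorphism $w$ is zero and preserves Witt classes. Now use (W1).
\end{proof}

\begin{remark}
In \cite[Theorems A and B]{TY} the image of $w$ is related to a shift of supercohomology cocycles whose period is $1$, $2$, or $4$. Proposition~\ref{all charges} shows that the index of the image can also be $8$ or $16$, so it is not always equal to that period.
\end{remark}

\end{document}
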